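# Curvature multiplicities and a prime number theorem for integral circle packings of large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r(n)$ be the number of circles of curvature $n$ in a bounded integral Kleinian circle packing of dimension $\delta$. If $\delta$ exceeds an absolute constant $\delta_0<2$, we prove the expected asymptotic formula for $r(n)$ for almost all $n$, with a power saving. This gives a prime number theorem for the circles of the packing. No tangencies or congruence Fuchsian subgroups are assumed. Every Schmidt arrangement contains infinitely many packings to which the theorem applies.

## 1. Introduction

A *bounded Kleinian circle packing* $\mathcal P$ is an infinite family of circles bounding disjoint open discs in $\widehat{\mathbb C}$, one of which contains $\infty$, such that the complement of the discs is the limit set of a geometrically finite Kleinian group $\Gamma$. Its *dimension* $\delta$ is the Hausdorff dimension of that limit set. The packing is *integral* if all curvatures (reciprocal radii, negative for the outer circle) are integers. An integer is *admissible* if, for every $q$, it is congruent modulo $q$ to a curvature.

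Let $r(n)$ be the number of circles of curvature $n$, and let $\mathcal N(N)=\sum_{1\le n\le N}r(n)$. An integral packing determines an imaginary quadratic field $K$ (Lemma 2.1). Let $\mathcal O$ be its ring of integers and $\chi$ its quadratic character, and put
$$\mathfrak s(n)=\prod_{p\mid n}\Big(1-\frac{\chi(p)}p\Big).$$

Stange [St, Theorem 1.4] counted the circles of reduced curvature $n$ in the Schmidt arrangement $\mathrm{PSL}_2(\mathcal O)\widehat{\mathbb R}$, up to symmetry, by matching them with ideal classes. For $n>1$ their number is a constant times $n\mathfrak s(n)$. We study the same count in a packing, where the group is thin.

### Previous results

- **The total count.** One has $\mathcal N(N)\sim \mathrm{const}\cdot N^\delta$ [KO, OS]. See Edwards [E] for recent error terms.
- **Which integers occur.** For Apollonian packings it was conjectured that $r(n)>0$ for all large admissible $n$ [GLMWY, FS]. After work of Sarnak [Sa] and Bourgain–Fuchs [BF], Bourgain and Kontorovich [BK2] proved this with $O(N^{1-\eta})$ exceptions up to $N$. Haag, Kertzer, Rickards and Stange [HKRS] showed that there can be $\gg\sqrt N$ exceptions.
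- **Other packings.** Fuchs, Stange and Zhang [FSZ] extended [BK2] to groups containing a congruence subgroup of $\mathrm{PSL}_2(\mathbb Z)$, under a tangency hypothesis; see also [RS]. They asked for a method that does not need the congruence subgroup. These proofs use a very sparse subset of the circles. The one in [FSZ] finds about $n^{(\delta-1)/100}$ circles of curvature $n$, out of an expected $n^{\delta-1}$.
- **Primes.** For primitive Apollonian packings, Fuchs and Sanden [FS, Conjecture 1.2] conjectured that $\sum_{p\le N}r(p)\log p\sim L(2,\chi)\mathcal N(N)$. Kontorovich and Oh [KO] proved an upper bound of this order. Many distinct primes occur [Sa, Bo, BK2].

To my knowledge, there was no Kleinian packing for which either an asymptotic formula for typical $r(n)$, or a lower bound of the correct order for the number of prime circles, was known.

### New results

**Theorem 1.** *There is an absolute constant $\delta_0<2$ with the following property. Let $\mathcal P$ be a bounded integral Kleinian circle packing of dimension $\delta>\delta_0$. Then there are $\eta\in(0,1)$ and a periodic function $A:\mathbb Z\to[0,\infty)$, positive exactly at the admissible integers, such that*
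$$\sum_{1\le n\le N}\big|r(n)-A(n)\mathfrak s(n)n^{\delta-1}\big|^2\ll N^{2\delta-1-\eta}.$$

**Corollary 2.** *For such a packing the following hold.*

1. *All but $O(N^{1-\eta/4})$ admissible $n\in[1,N]$ satisfy*
$$r(n)=\big(1+O(n^{-\eta/4})\big)A(n)\mathfrak s(n)n^{\delta-1}.$$
2. *There is a constant $\kappa\ge 0$ such that*
$$\sum_{p\le N}r(p)\log p=\kappa\,\mathcal N(N)+O\big(N^\delta e^{-c\sqrt{\log N}}\big).$$
*It equals $L(2,\chi)$ up to a local factor at finitely many primes. It is positive if and only if, for every $q$, some curvature is coprime to $q$.*
3. *The Möbius function satisfies $\sum_{n\le N}r(n)\mu(n)=o(\mathcal N(N))$.*

**Proposition 3.** *Every Schmidt arrangement contains packings which, after scaling, are bounded integral Kleinian packings with outer curvature $-1$ and dimension arbitrarily close to $2$. There are also packings with these properties in which no two circles are tangent.*

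These examples have $\kappa>0$. The second family lies outside the scope of [FSZ], so even the density-one statement is new for it.

The proof gives a $\delta_0$ very close to $2$, which I have not computed. **The theorem does not cover the Apollonian packing**, where $\delta=1.3056\ldots$, and it does not assert that the exceptional set is finite.

### Method

The curvature of the image of a circle under $\gamma$ is a quadratic form in the four integer coordinates of the bottom row $u$ of $\gamma$ [St, Proposition 3.7]. We apply Cauchy–Schwarz in $u$ and forget that $u$ lies in a thin orbit. This costs little when $\delta$ is near $2$, as in [BK1], where the function of $u$ is linear.

We then need the values of two quadratic forms in $u$ to be uncorrelated. There are about as many vectors $u$ as pairs of values, so Parseval's identity just fails to prove this. The main new ingredient, Proposition 3.1, saves a power by using mixing on a Hilbert modular quotient attached to the two forms.

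**Conventions.** The letters $c,C$ denote positive *absolute* constants that may change from line to line. Implied constants may depend on $\mathcal P$ and on an arbitrarily small $\varepsilon>0$. We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from a real number $x$ to $\mathbb Z$.

## 2. Preliminaries

Following [St, §3], encode a circle of curvature $b$ and centre $a/b$ by the Hermitian matrix
$$H=\begin{pmatrix}b'&a\\ \bar a&b\end{pmatrix},\qquad \det H=-1.$$
The group $\mathrm{SL}_2(\mathbb C)$ acts by $g\cdot H=gHg^*$. For a row vector $u$ put $H[u]=uHu^*$, and let $w=(0,1)$. Then $b(g\cdot H)=H[wg]$.

**Lemma 2.1** (compare [KK]). *In proving Theorem 1 we may assume that $\Gamma$ is a torsion-free subgroup of $\mathrm{SL}_2(\mathcal O)$, that the circles are represented by a $\Gamma$-invariant set $\mathcal P\subset M_2(\mathcal O)$ of Hermitian matrices of one determinant $-D<0$, and that $r(n)=\#\{H\in\mathcal P:b(H)=n\}$.*

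*Proof.* The limit set is not contained in a circle, so $\Gamma$ is Zariski dense over $\mathbb R$. It therefore acts absolutely irreducibly on Hermitian matrices. Let $\mathcal L$ be the $\mathbb Z$-span of the matrices of the circles. The functionals $H\mapsto b(\gamma\cdot H)$ span the dual space and are integral on $\mathcal L$. Hence $\mathcal L$ is a lattice. The $\Gamma$-invariant quadratic forms make up a rational line, and $\det=-1$ on the circles. So $\det$ is rational on $\mathcal L_{\mathbb Q}$.

The functional $b$ is the pairing with the isotropic matrix $\mathrm{diag}(1,0)$, which therefore lies in $\mathcal L_{\mathbb Q}$. Choose a rational isotropic vector with $b=1$. After a translation it is $\mathrm{diag}(0,1)$. In the orthogonal complement of these two vectors, the entry $a$ runs over a rational plane in $\mathbb C$ on which $|a|^2$ is rational. Such a plane is $a_0K$ for an imaginary quadratic field $K$. Acting by $\mathrm{diag}(a_0^{-1},1)$ preserves $b$ and identifies $\mathcal L_{\mathbb Q}$ with the Hermitian matrices over $K$.

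The stabiliser of $\mathcal L$ is now commensurable with $\mathrm{SL}_2(\mathcal O)$. Replace $\Gamma$ by a subgroup of finite index and clear denominators. The last step multiplies all curvatures by a fixed integer $m$. This does not affect the theorem, because $\mathfrak s(mn)/\mathfrak s(n)$ is periodic. ∎

The circle $H$ now has radius $\sqrt D/|b|$. Write points of $\mathbb H^3$ as $(\xi,t)$ and put $o=(0,1)$. The plane $\Pi_H$ bounded by the circle satisfies
$$\sinh d\big((\xi,t),\Pi_H\big)=\frac{\big|b(|\xi-a/b|^2+t^2)-D/b\big|}{2t\sqrt D}.\tag{2.1}$$
For $H\in\mathcal P$ we have $\|H\|\asymp|b(H)|\asymp\cosh d(o,\Pi_H)$, since the packing is bounded. Also
$$\mathcal N(N)\ll N^2,\qquad r(n)\ll n^{1+\varepsilon}.\tag{2.2}$$
The first bound follows by comparing areas. For the second, choose $b'=O(n)$ and apply the divisor bound to $|a|^2=nb'+D$.

Let $\Gamma(q)$ be the kernel of reduction of $\Gamma$ modulo $q$. We use four standard facts.

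**(F1)** [Ah] There are finitely many $\Gamma$-orbits in $\mathcal P$. For each stabiliser $\Gamma_H$, the surface $\Gamma_H\backslash\Pi_H$ has finite area.

**(F2)** [Bw] There are finitely many orbits of parabolic points. The stabiliser of each acts cocompactly on the rest of the limit set. The group $\Gamma$ acts cocompactly on the convex hull of the limit set with invariant horoballs at these points removed.

**(F3)** [LP, Su] If $\delta>1$, the spectrum below $1$ of the positive Laplacian $\Delta$ on $\Gamma(q)\backslash\mathbb H^3$ consists of finitely many eigenvalues of finite multiplicity. The lowest is $\delta(2-\delta)$. It is simple, with eigenfunction
$$\int\Big(\frac t{|\xi-\xi'|^2+t^2}\Big)^\delta d\nu(\xi')$$
for a finite positive measure $\nu$ on the limit set.

**(F4)** (Strong approximation [No].) The closure of $\Gamma$ in $\mathrm{SL}_2(\widehat{\mathcal O})$ is open.

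## 3. A bilinear estimate for two Hermitian forms

For $\phi\in\ell^2(\mathbb Z)$ write $\phi(n)=\int_0^1\hat\phi(\theta)e(n\theta)\,d\theta$. Define the minor arcs
$$\mathfrak m(Q,N)=\{\theta\in\mathbb R/\mathbb Z:\ \|q\theta\|>Q/N\text{ for all }1\le q\le Q\}.$$
In this section implied constants depend only on $K,D,\varepsilon$.

**Proposition 3.1.** *Let $2\le Y\le U$ and $1\le Q\le U$. Let $H_1,H_2\in M_2(\mathcal O)$ be Hermitian of determinant $-D$ and norm at most $Y$, with*
$$|\operatorname{tr}(H_2\operatorname{adj}H_1)|>4D^2.\tag{3.1}$$
*Let $W$ be smooth on $\mathbb C^2$ and supported in $|u|\le2$. If $\hat\phi_1$ is supported in $\mathfrak m(Q,U^2)$, then*
$$\sum_{u\in\mathcal O^2}W(u/U)\phi_1(H_1[u])\phi_2(H_2[u])\ll Y^CQ^{-c}U^{2+\varepsilon}\|W\|_{C^{12}}\|\phi_1\|_2\|\phi_2\|_2.$$

We normalise the three norms on the right to be $1$. We may assume that $Y$ is large in terms of $K$ and $D$.

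### 3.1. A real quadratic field

Put $J=H_2\operatorname{adj}H_1$, acting on row vectors. Its trace is a rational integer and its determinant is $D^2$. By (3.1), $(\operatorname{tr}J)^2-4D^2$ is positive and not a square. So $L=\mathbb Q[J]$ is a real quadratic field, and $\mathfrak o=\mathbb Z[J]$ is an order of discriminant at most $Y^C$.

We have $JH_1=-DH_2$. Since $\phi_2$ is arbitrary, we may replace $H_2$ by $JH_1$. Put
$$\alpha(\theta)=\theta_1+\theta_2J\in L\otimes\mathbb R\cong\mathbb R^2.$$
The sum in the proposition equals
$$\iint_{[0,1]^2}\mathcal K(\theta)\hat\phi_1(\theta_1)\hat\phi_2(\theta_2)\,d\theta,\qquad \mathcal K(\theta)=\sum_uW(u/U)\,e\big((\alpha(\theta)H_1)[u]\big).\tag{3.2}$$

The eigenlines of $J$ are orthogonal for $H_1$, because $JH_1$ is Hermitian. The eigenvalues differ by at least $1$, so unit eigenvectors $u',u''$ satisfy $|\det(u',u'')|\ge Y^{-C}$. Moreover $H_1[u']H_1[u'']=-D|\det(u',u'')|^2$. Rescaling them gives coordinates $z=(z_1,z_2)$ in which $\alpha=(\alpha_1,\alpha_2)$ acts diagonally and
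$$(\alpha H_1)[u]=\alpha_1|z_1|^2-\alpha_2|z_2|^2.$$
The coordinate change and its inverse have norm at most $Y^C$.

Let $f$ and $\mathcal Z$ be $W$ and $\mathcal O^2$ in these coordinates. The form $B(z,z')=2\operatorname{Re}(z_1\bar z_1'-z_2\bar z_2')$ is integral on $\mathcal Z$. The dual lattice satisfies $\mathcal Z^*\subset m^{-1}\mathcal Z$, where $m=D|\operatorname{disc}K|$.

### 3.2. The theta function

Let $G=\mathrm{SL}_2(L\otimes\mathbb R)=\mathrm{SL}_2(\mathbb R)^2$ act unitarily on $L^2(\mathbb C^2)$ by the Weil representation of the binary forms $|z_1|^2$ and $-|z_2|^2$ (see [LV]). It has the following properties.

- The element $n(\alpha)=\left(\begin{smallmatrix}1&\alpha\\0&1\end{smallmatrix}\right)$ acts as multiplication by $e(\alpha_1|z_1|^2-\alpha_2|z_2|^2)$.
- The element $\mathsf a=\mathrm{diag}(U^{-1},U)$ sends $f(z)$ to $U^{-2}f(z/U)$.
- The Weyl element acts as a multiple of the Fourier transform for $B$.
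- The Lie algebra acts by fixed differential operators of order at most $2$ with polynomial coefficients.
- There is no nonzero $\mathrm{SO}(2)^2$-fixed vector, since the weights in each factor are nonzero.
- For $v=(z,z')$ let $\pi(v)f(y)=e\big(B(y,z')+\frac12B(z,z')\big)f(y+z)$. Then $g^{-1}\pi(v)g=\pi(vg)$.

Define $\Theta(g)=\sum_{z\in\mathcal Z}(gf)(z)$ and $x(\theta)=n(\alpha(\theta))\mathsf a$. Then
$$\mathcal K(\theta)=U^2\Theta(x(\theta)),\qquad x(\theta+U^{-2}\theta')=x(\theta)\,n(\alpha(\theta')).\tag{3.3}$$

The function $\Theta$ is left invariant under $n(\mathfrak o)$. By Poisson summation it is also invariant under the lower unipotent matrices with entry in $m^2\mathfrak o$. Put $\ell=m^2[\mathcal O_L:\mathfrak o]$. Since $L$ is real quadratic, Vaserstein's theorem [Va, Li] says that the elementary matrices with entry in $\ell\mathcal O_L$ generate a group containing the principal congruence subgroup $\Lambda\subset\mathrm{SL}_2(\mathcal O_L)$ of level $\ell^2$. So $\Theta$ is a function on $\mathcal X=\Lambda\backslash G$. By Siegel's volume formula, $\mathcal X$ has volume at most $Y^C$ for a fixed Haar measure on $G$.

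Fix a left invariant Riemannian metric on $G$. Let $\lambda(g)$ be the length of a shortest nonzero vector of the lattice $\mathcal O_L^2g\subset\mathbb R^4$.

**Lemma 3.2.** $|\Theta(g)|+|\nabla\Theta(g)|\ll Y^C(1+\lambda(g)^{-2})$.

*Proof.* We use Weyl differencing, as in [BGHM]. Expanding the square and applying Poisson summation gives
$$|\Theta(g)|^2\ll\sum_{v\in\mathcal Z\times\mathcal Z^*}|\langle\pi(vg)f,f\rangle|\ll Y^C\sum_{v\in\mathcal Z\times\mathcal Z^*}(1+|vg|)^{-10}.$$
Write $\mathcal O=\mathbb Z[\tau]$. The vectors $(1,0)$ and $(\tau,0)$ are independent over $L$, because $K\otimes L$ is a field. Their $\mathfrak o$-span has index at most $Y^C$ in $\mathcal O^2$. Dividing them by $m$ times this index gives an $L$-basis, of distortion at most $Y^C$, in which $\mathcal Z^*$ has integral coordinates. Hence
$$|\Theta(g)|\ll Y^C\sum_{v\in\mathcal O_L^2}(1+|vg|)^{-5}.$$

Let $\lambda_1\le\dots\le\lambda_4$ be the successive minima of $\mathcal O_L^2g$. Its covolume is at least $1$, so $\lambda_4\gg1$. Any three independent lattice vectors, together with their multiples by $J$, span $\mathbb R^4$. So $\lambda_3\ge Y^{-C}$. A ball of radius $R\ge1$ about $0$ therefore contains
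$$\ll\prod_i(1+R/\lambda_i)\ll Y^CR^4(1+\lambda_1^{-2})$$
lattice points. This bounds $\Theta$. For the gradient, apply the same argument to the Lie derivatives of $f$. ∎

Let $T\ge4$ be a parameter, let $\omega(y)=\min(1,\max(0,y-1))$, and put
$$\Psi=\Theta\cdot\omega(T\lambda^2).$$
For a function $F$ on $\mathcal X$, let $\langle F\rangle$ be its Haar mean. Let $\|F\|$ be its supremum norm plus its Lipschitz constant.

Since $\log\lambda$ is $O(1)$-Lipschitz, $\|\Psi\|\ll Y^CT$. The function $\lambda$ is right $\mathrm{SO}(2)^2$-invariant, whereas $\Theta$ has mean zero on every $\mathrm{SO}(2)^2$-orbit. Hence $\langle\Psi\rangle=0$. Finally, $\Psi(x(\theta))$ is $\mathbb Z^2$-periodic.

### 3.3. The bounded part

We use uniform mixing on congruence quotients:
$$\big|\langle F_1(\cdot\,g)F_2\rangle-\langle F_1\rangle\langle F_2\rangle\big|\ll\|g\|^{-c}\|F_1\|\|F_2\|,\tag{3.4}$$
with constants independent of $L$ and $\Lambda$. Indeed, by Gelbart–Jacquet [GJ] and the temperedness of the continuous spectrum, each factor of $G$ has almost $L^4$ matrix coefficients on the orthogonal complement of the constants. Then [CHH] gives (3.4) with Sobolev norms, and mollification gives the stated form.

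The next lemma combines equidistribution with mixing, following an idea of Venkatesh [Ve].

**Lemma 3.3.** *For bounded Lipschitz $F$ on $\mathcal X$,*
$$\int_0^1\Big|\int_0^1F(x(\theta))\,d\theta_2-\langle F\rangle\Big|^2d\theta_1\ll Y^CU^{-c}\|F\|^2.$$

*Proof.* We first show, by Margulis's thickening argument, that
$$\iint_{[0,1]^2}F(x(\theta))\,d\theta=\langle F\rangle+O(Y^CU^{-c}\|F\|).\tag{3.5}$$
Smooth the indicator of $[0,1]^2$ at a scale $\rho<1$. Take a smooth probability density on the $\rho$-ball in the lower triangular subgroup. Push the product measure to $\mathcal X$ by $(\theta,p)\mapsto\Lambda n(\alpha(\theta))p$.

The support in $G$ has norm at most $Y^C$, so it maps at most $Y^C$-to-one to $\mathcal X$. The resulting density $F_2$ therefore has $\|F_2\|\ll(Y/\rho)^C$. The element $\mathsf a^{-1}p\mathsf a$ stays within $O(\rho)$ of the identity. So the integral in (3.5) is $\langle F(\cdot\,\mathsf a)F_2\rangle+O(\rho\|F\|)$. Apply (3.4) and take $\rho$ to be a small negative power of $U$.

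For the lemma, assume $\langle F\rangle=0$ and put $F_S(x)=S^{-1}\int_0^SF(xn(sJ))\,ds$ for $S\ge1$. By (3.3), replacing $F$ by $F_S$ changes the inner integral by $O(SU^{-2}\|F\|)$. By (3.4), $\langle|F_S|^2\rangle\ll S^{-c}\|F\|^2$. Also $\||F_S|^2\|\ll(YS)^C\|F\|^2$. Apply Cauchy–Schwarz in $\theta_2$, then (3.5) to $|F_S|^2$, and take $S$ to be a small power of $U$. ∎

**Lemma 3.4.** $\displaystyle\iint\Psi(x(\theta))\hat\phi_1(\theta_1)\hat\phi_2(\theta_2)\,d\theta\ll(YT)^CU^{-c}$.

*Proof.* By periodicity and (3.3), for any $S\ge1$ the integral equals
$$\int_0^1\Big(\frac1S\int_0^S\!\int_0^1\Psi(x(\theta)n(s))\,\hat\phi_1(\theta_1+sU^{-2})\hat\phi_2(\theta_2)\,d\theta_2\,ds\Big)d\theta_1.$$
For fixed $\theta_1$, let $\nu(\theta_1)$ be the norm of the bilinear form with kernel $\Psi(x(\theta)n(s))$ on $L^2([0,S],ds/S)\times L^2([0,1])$. By Cauchy–Schwarz the expression has modulus at most $\|\nu\|_2\le\|\nu\|_4$.

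Put $F_{s,s'}(x)=\Psi(xn(s))\overline{\Psi(xn(s'))}$. Compose the operator with its adjoint and take the Hilbert–Schmidt norm. This gives
$$\nu(\theta_1)^4\le S^{-2}\iint_{[0,S]^2}\Big|\int_0^1F_{s,s'}(x(\theta))\,d\theta_2\Big|^2ds\,ds'.$$
Here $\|F_{s,s'}\|\ll(YTS)^C$. Since $\langle\Psi\rangle=0$, (3.4) gives $\langle F_{s,s'}\rangle\ll(YT)^C(1+|s-s'|)^{-c}$. Lemma 3.3 now yields
$$\|\nu\|_4^4\ll(YT)^C(S^{-c}+S^CU^{-c}).$$
Take $S$ to be a small power of $U$. ∎

### 3.4. The part in the cusps

**Lemma 3.5.** $\displaystyle\iint(\Theta-\Psi)(x(\theta))\hat\phi_1(\theta_1)\hat\phi_2(\theta_2)\,d\theta\ll Y^CU^\varepsilon(T^{-1}+Q^{-1})^{1/2}$.

*Proof.* For $q,a\in\mathcal O_L$ we have $(q,-a)x(\theta)=\big(q/U,\ U(q\alpha(\theta)-a)\big)$. So $\lambda(x(\theta))\ge1/U$, and a nonzero lattice vector of length at most $1$ has $q\ne0$. By Lemma 3.2,
$$|(\Theta-\Psi)(x(\theta))|\ll Y^C\sum_VV\,1_{E_V}(\theta),\qquad E_V=\{\theta:\lambda(x(\theta))^2\le1/V\},$$
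where $V$ runs over the powers of $2$ in $[T/4,U^2]$. We apply Schur's test to each $V1_{E_V}$.

Identify $\mathfrak o$ with $\mathbb Z^2$ by the basis $1,J$. If $\theta\in E_V$, multiplying a short vector by $[\mathcal O_L:\mathfrak o]$ gives $q,a\in\mathfrak o$ with $q\neq0$ and
$$|q|,|qJ|\le P:=\frac{Y_1U}{\sqrt V},\qquad|\theta_1q+\theta_2qJ-a|\le\rho:=\frac{Y_1}{U\sqrt V}.$$
Here $Y_1$ is a fixed absolute power of $Y$. Note that $\rho P=Y_1^2/V$ and $\rho/P=U^{-2}$.

Let $p=hp'\in\mathbb Z^2$, with $h\geq1$, $p'$ primitive and $|p|\le P$, and let $y\in\mathbb R^2$. Consider the set of $t\in[0,1]$ for which $y+tp$ is within $\rho$ of $\mathbb Z^2$. This set
$$\text{is empty unless }\|\det(y,p')\|\le\rho|p'|,\text{ and has measure }\ll Y_1^2\rho/|p'|.\tag{3.6}$$
Indeed, $y+tp$ traverses a closed geodesic of length $|p'|$ in the torus. Lattice points $a$ modulo $\mathbb Zp'$ are indexed by the integer $\det(a,p')$. Those within $\rho$ of the line satisfy $|\det(a-y,p')|\le\rho|p'|\le Y_1^2$, and each accounts for length at most $2\rho$.

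*Fixed $\theta_2$.* Apply (3.6) with $p=q$ to get
$$V\int1_{E_V}\,d\theta_1\ll VY_1^2\rho\sum_{h\le P}\ \sum_{|p'|\le P/h}\frac1{|p'|}\ll Y_1^4U^\varepsilon.\tag{3.7}$$

*Fixed $\theta_1\in\mathfrak m(Q,U^2)$.* Apply (3.6) with $p=qJ=hp'$ and $y=\theta_1q$. Put $k=\det(q,p')$. Then $hk=\mathrm N_{L/\mathbb Q}(q)\ne0$, so $h\,\mathrm N_{L/\mathbb Q}(p')=D^2k$. A given $k$ arises from $O(U^\varepsilon)$ values of $q$. To see this, use the divisor bound for $h$ and for the ideal $p'\mathcal O_L$. That ideal has $O(\log U)$ generators of the allowed size.

In a dyadic range $R\le|p'|<2R$ with $R\le P$, a contributing $k$ satisfies
$$0<|k|\le k_0:=2PR,\qquad\|k\theta_1\|\le\rho_0:=2\rho R.$$
There are $\ll k_0(\rho_0+Q^{-1})$ such $k$. For this, consider the integer points $(k,j)$ with $|k|\le k_0$ and $|k\theta_1-j|\le\rho_0$. If they span $\mathbb R^2$, their number is $O(k_0\rho_0)$, by area. Otherwise they are $0,\pm v,\dots,\pm iv$ for some $v=(k_1,j_1)$, and we may assume $k_1\neq0$. If $i\ge k_0/Q$, then $|k_1|\le Q$ and $\|k_1\theta_1\|\le Q/U^2$. This contradicts $\theta_1\in\mathfrak m(Q,U^2)$.

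Therefore
$$V\int1_{E_V}\,d\theta_2\ll U^\varepsilon\sum_RV\frac{Y_1^2\rho}R\,PR\Big(\rho P+\frac1Q\Big)\ll Y^CU^{\varepsilon}\Big(\frac1T+\frac1Q\Big).\tag{3.8}$$
Schur's test with (3.7) and (3.8) proves the lemma. ∎

Take $T=4U^{c'}$ with $c'$ small and absolute. Proposition 3.1 follows from (3.2), (3.3) and Lemmas 3.4 and 3.5, since $Q\le U$. ∎

## 4. The minor arcs

Fix a smooth $\psi:\mathbb R\to[0,1]$ supported in $[1/2,3]$ and equal to $1$ on $[1,2]$. Let $N$ be large, and put $Q=N^{1/1000}$ and $\mathfrak m=\mathfrak m(Q,N)$.

**Proposition 4.1.** $\displaystyle\int_{\mathfrak m}\Big|\sum_nr(n)\psi(n/N)e(n\theta)\Big|^2d\theta\ll N^{3-c}$.

The essential point is that $c$ does not depend on $\mathcal P$.

*Proof.* By duality it suffices to show that
$$\Sigma=\sum_{H\in\mathcal P}\psi(b(H)/N)\phi(b(H))$$
satisfies $|\Sigma|^2\ll N^{3-c}$ whenever $\|\phi\|_2=1$ and $\hat\phi$ is supported in $\mathfrak m$. Let $M$ be a small absolute power of $N$, to be chosen, and set
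$$Y=M^4,\qquad U^2=N/M^3,\qquad\mathcal Y=\{H\in\mathcal P:\|H\|\le Y\}.$$

**Step 1: factoring the circles.** Call $H\in\mathcal P$ with $N/2\le b(H)\le3N$ *good* if some $\gamma\in\Gamma$ has $|w\gamma|\le U$ and $\gamma^{-1}\cdot H\in\mathcal Y$. We claim that all but $O(N^2M^{-2/3})$ of these circles are good.

Take a point $\xi$ on the circle, and let $\zeta=(\xi,t)$ with $t=M^{7/2}/N$. Suppose that $d(\zeta,\gamma o)\le\frac13\log M$ for some $\gamma\in\Gamma$. The point $\gamma o$ has height $|w\gamma|^{-2}$, so $|w\gamma|^2\le M^{1/3}/t\le U^2$. By (2.1),
$$\|\gamma^{-1}\cdot H\|\asymp\cosh d(\gamma o,\Pi_H)\ll M^{1/3}Nt=o(Y).$$
So $H$ is good.

Suppose instead that $d(\zeta,\Gamma o)>\frac13\log M$. The point $\zeta$ is within bounded distance of the convex hull of the limit set. By (F2), it lies at depth at least $\frac13\log M-O(1)$ in one of the horoballs. Each of the finitely many orbits of parabolic points is represented by a $\Gamma$-orbit of column vectors in $\mathcal O^2$. The depth at the vector with entries $p,q$ is
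$$-\log\frac{|q\xi-p|^2+|q|^2t^2}{t}+O(1).$$
So there are $p,q\in\mathcal O$ with
$$|q\xi-p|^2+|q|^2t^2\ll tM^{-1/3}.$$
Here $q\ne0$, since $\infty$ is not a limit point.

Put $\rho_q=(tM^{-1/3})^{1/2}/|q|$. Then $\rho_q\gg t\ge1/N$, so the whole disc of $H$ lies within $O(\rho_q)$ of $p/q$. There are $O(M^{-1/3}/t)$ choices of $q$, and $O(|q|^2)$ choices of $p$ for each. These neighbourhoods have total area $O(M^{-2/3})$. Our discs are disjoint and have area $\asymp N^{-2}$, which proves the claim.

**Step 2: a smooth partition of unity.** Fix a smooth $\psi_0:\mathbb C^2\to[0,1]$ equal to $1$ for $|u|\le1$ and supported in $|u|\le2$. Fix a smooth $\iota:[0,\infty)\to[0,1]$ with $\iota(y)=1/y$ for $y\ge1$. When $H[u]\ne0$, put
$$m(u,H)=\sum_{\gamma\in\Gamma:\ \gamma^{-1}\cdot H\in\mathcal Y}\psi_0(u\gamma/U).$$
Then $m(u\gamma,\gamma^{-1}\cdot H)=m(u,H)$. For $H\in\mathcal Y$, define $W_H$ on $\mathbb C^2$ by
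$$W_H(u/U)=\psi(H[u]/N)\,\psi_0(u/U)\,\iota(m(u,H)).$$

We claim that $\|W_H\|_{C^{12}}\ll M^C$. Let $\Phi(u,H)$ be the matrix with rows $u$ and $\overline{uH}\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Direct calculation gives
$$\det\Phi(u,H)=H[u],\qquad\Phi(u\gamma,\gamma^{-1}\cdot H)=\Phi(u,H)\gamma.$$
Solving for $\gamma$ shows that the sum defining $m$ is locally finite. Near the support of $W_H(\cdot/U)$, it shows that every contributing $\gamma$ has $\|\gamma\|\ll U^2Y/N=M$. There are $O(M^8)$ such $\gamma$, and the claim follows.

Substituting $(u,H')=(w\gamma,\gamma^{-1}\cdot H)$ gives
$$\begin{aligned}\Sigma'&:=\sum_{H\in\mathcal P}\psi(b(H)/N)\,m(w,H)\,\iota(m(w,H))\,\phi(b(H))\\&=\sum_{u\in w\Gamma}\ \sum_{H'\in\mathcal Y}W_{H'}(u/U)\phi(H'[u]).\end{aligned}$$
Here $\gamma\mapsto w\gamma$ is injective, because $\Gamma$ is torsion-free and acts discontinuously at $\infty$. Good circles have $m(w,H)\ge1$, so they have the same weight in $\Sigma$ and $\Sigma'$. Step 1, (2.2) and Cauchy–Schwarz give
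$$|\Sigma-\Sigma'|^2\ll N^{3+\varepsilon}M^{-2/3}.$$

**Step 3: Cauchy–Schwarz in $u$.** Extending the sum to all of $\mathcal O^2$ gives
$$|\Sigma'|^2\ll U^4\sum_{H,H'\in\mathcal Y}\Big|\sum_{u\in\mathcal O^2}(W_HW_{H'})(u/U)\,\phi(H[u])\overline{\phi(H'[u])}\Big|.$$

Only $O(Y^2)$ pairs fail (3.1). Indeed, for two distinct inner circles with radii $\rho\le\rho'$, separated by a gap $g$,
$$\operatorname{tr}(H'\operatorname{adj}H)=D\,\frac{(\rho+\rho'+g)^2-\rho^2-\rho'^2}{\rho\rho'}\ge2D(1+g/\rho).$$
So failure of (3.1) forces $g\ll\rho$. By disjointness, each circle has $O(1)$ circles at least as large within that distance. The diagonal and the outer circle contribute $O(|\mathcal Y|)=O(Y^2)$ further pairs.

For these pairs the inner sum is $O(U^2N^\varepsilon)$ by Cauchy–Schwarz. This is because $H[u]=n$ has $O(U^2N^\varepsilon)$ solutions with $|u|\le2U$: fix $u_1$ and use
$$|bu_2+au_1|^2=bn+D|u_1|^2.$$

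For the other $O(Y^4)$ pairs we apply Proposition 3.1, noting that $\mathfrak m\subset\mathfrak m(Q/M^3,U^2)$. Altogether,
$$|\Sigma'|^2\ll N^\varepsilon U^6(Y^2+M^CQ^{-c})\ll N^{3+\varepsilon}(M^{-1}+M^CQ^{-c}).$$
Choose $M$ to be a small enough absolute power of $Q$. ∎

## 5. The major arcs

Put $\sigma=2-\frac1{25}$ and assume $\delta>\sigma$. Here too we need exponents that do not depend on $\mathcal P$. The first lemma uses the multiplicity argument of Sarnak–Xue [SX] and Gamburd [Ga].

**Lemma 5.1.** *There is $q_0$ such that, for every $q$, each $L^2$ eigenfunction on $\Gamma(q)\backslash\mathbb H^3$ with eigenvalue $s(2-s)$, $s>\sigma$, is $\Gamma(q_0)$-invariant.*

*Proof.* Let $E$ be an irreducible representation of $\Gamma/\Gamma(q)$ in the eigenspace, of dimension $k$. Let $\ell$ be the least integer such that $\Gamma(\ell)$ acts trivially on $E$. It suffices to bound $\ell$, and we may assume $\ell\geq2$.

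*First, $\ell\ll k^4$.* By (F4) and Frobenius reciprocity, $E$ lies in an irreducible representation $E'=\bigotimes_{\mathfrak p}E_{\mathfrak p}$ of $\mathrm{SL}_2(\widehat{\mathcal O})$ of dimension $O(k)$. Let $\mathfrak a$ be the largest ideal such that $n(\mathfrak a\widehat{\mathcal O})$ acts trivially. The tensor product structure shows that $E'$ contains a character of $n(\widehat{\mathcal O})$ of conductor exactly $\mathfrak a$. It also contains all conjugates of this character under diagonal matrices. Their number is $|((\mathcal O/\mathfrak a)^\times)^2|\gg(\mathrm N\mathfrak a)^{1/2}$.

The kernel of $E'$ contains both unipotent groups of level $\mathfrak a$. Over each local ring these generate a group containing the congruence subgroup of level $\mathfrak a^2$. So $\ell\le(\mathrm N\mathfrak a)^2\ll k^4$.

*Second, $k\ll\ell^{6(2-s)+\varepsilon}$.* Let $f_1,\dots,f_k$ be a basis of $E$, orthonormal on $\Gamma(\ell)\backslash\mathbb H^3$. The function $F=(\sum|f_i|^2)^{1/2}$ is $\Gamma$-invariant. On $\Gamma\backslash\mathbb H^3$ it satisfies
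$$\|F\|_2^2\ge k\ell^{-6},\qquad\|\nabla F\|_2^2\le\tfrac12\|F\|_2^2.$$
So at least half of $\|F\|_2^2$ comes from the spectrum below $1$. By (F3), that spectral subspace is fixed and finite-dimensional. Hence a fixed proportion of the mass of $F$ lies in a fixed compact set. At some point $z$ of this set, $F(z)^2\gg k\ell^{-6}$.

Let $e^{2R}=\ell^6$. Convolution with the indicator of a ball of radius $R$ acts on $E$ by a scalar $\gg e^{sR}$. Two such balls with centres at distance $d$ meet in volume $O(e^{2R-d})$. Bessel's inequality therefore gives
$$e^{2sR}F(z)^2\ll\sum_{\gamma\in\Gamma(\ell):\ d(z,\gamma z)\le2R}e^{2R-d(z,\gamma z)}.$$

Elements of $\Gamma(\ell)$ have diagonal entries $\equiv1\pmod\ell$ and trace $\equiv2\pmod{\ell^2}$. By the divisor bound for the other two entries, the number with $\|\gamma\|^2\le X$ is
$$\ll X^\varepsilon(1+X/\ell^2)(1+X/\ell^4)+X.$$
This is $O(X^{1+\varepsilon})$ for $X\ll\ell^6$. Since $\|\gamma\|^2\asymp e^{d(z,\gamma z)}$, we get $\ell^{6s}k\ell^{-6}\ll\ell^{6+\varepsilon}$, as claimed.

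The two bounds give $\ell\ll\ell^{24/25+\varepsilon}$, so $\ell\ll1$. ∎

Enlarge $q_0$ so that $2D\operatorname{disc}K$ divides it and the closure of $\Gamma$ contains the congruence subgroup of level $q_0$. Let $\mathcal E\subset(\sigma,\delta]$ be the finite set of parameters $s$ occurring at level $q_0$.

**Lemma 5.2.** *For each $\Gamma(q_0)$-orbit $\mathcal C\subset\mathcal P$ there are real numbers $\beta_s(\mathcal C)$, $s\in\mathcal E$, with $\beta_\delta(\mathcal C)>0$ and the following property. Let $q_0\mid q$, and let $m_q$ be the number of $\Gamma(q)$-orbits in $\mathcal C$. For $H_0\in\mathcal C$ and smooth $\varphi$ supported in $[1/2,3]$,*
$$\sum_{H\in\Gamma(q)\cdot H_0}\varphi\Big(\frac{b(H)}N\Big)=\frac1{m_q}\sum_{s\in\mathcal E}\beta_s(\mathcal C)\int\varphi\Big(\frac xN\Big)x^{s-1}dx+O\big(q^6\|\varphi\|_{C^4}N^{2-1/50}\big).$$

*Proof.* We integrate a point-pair kernel over a plane, as in [E]. Normalise $\|\varphi\|_{C^4}=1$. Let $t=N^{1/100}$ and $z_t=(0,t)$, and put
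$$g(\rho)=\cosh\rho\cdot\varphi\Big(\frac{2\sqrt D\,|\sinh\rho|}{tN}\Big),\qquad k(\rho)=-\frac{g'(\rho)}{2\pi\sinh\rho}.$$
The integral of $k(d(z,\cdot))$ over a plane at distance $\rho$ from $z$ is $g(\rho)/\cosh\rho$. Let $k_q(z,z')=\sum_{\gamma\in\Gamma(q)}k(d(z,\gamma z'))$ and $S_q=\Gamma(q)_{H_0}\backslash\Pi_{H_0}$. Unfolding and (2.1) give
$$\int_{S_q}k_q(z_t,z')\,dz'=\sum_{H\in\Gamma(q)\cdot H_0}\varphi\Big(\frac{|b+b't^{-2}|}N\Big).$$
By (2.2), this differs from the desired sum by $O(N^2t^{-2})=O(N^{2-1/50})$.

The kernel $k_q$ has spectral multiplier $h(s)=\int_{\mathbb R}g(\rho)e^{(s-1)\rho}d\rho$. Integration by parts and a change of variable give
$$h(s)\ll(tN)^\sigma|s|^{-4}\qquad(1\le\operatorname{Re}s\le\sigma),$$
$$h(s)=\tfrac12\big(t/\sqrt D\big)^s\int\varphi(x/N)x^{s-1}dx+O(tN)\qquad(s\in\mathcal E).$$

*The spectrum outside $\mathcal E$.* Let $\nu(z)=\#\{\gamma\in\Gamma:d(z,\gamma z)\le2\}$. The local elliptic estimate gives $|F(z)|\ll\nu(z)^{1/2}\|(1+\Delta)F\|_2$ on $\Gamma(q)\backslash\mathbb H^3$, uniformly in $q$. By Lemma 5.1, this part of the spectrum therefore contributes $O\big((tN)^\sigma\sqrt{\nu(z)\nu(z')}\big)$ to $k_q(z,z')$.

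We have $\nu(z_t)\ll1$. A cusp of $S_1$ has rank one in $\Gamma$, because a rank two translation group cannot preserve a family of disjoint discs containing a half-plane. Thus $\nu\ll y$ at height $y$ in such a cusp, and $\int_{S_1}\nu^{1/2}<\infty$. The contribution to the integral over $S_q$ is $O(q^6(tN)^\sigma)=O(q^6N^{2-1/50})$.

*The spectrum in $\mathcal E$.* Let $f_j$ be a real orthonormal basis of these eigenfunctions at level $q_0$, with parameters $s_j$. By Lemma 5.1 they contribute
$$\frac1{m_q}\sum_jh(s_j)f_j(z_t)\int_{S_{q_0}}f_j.$$
It remains to show that $f_j(z_t)=a_jt^{-s_j}+O(t^{-s_j-2})$ for constants $a_j$.

For large $R_0$, the region $|\xi|^2+y^2>R_0^2$ embeds in the quotient. Multiply $f_j$ by a smooth radial cutoff supported there and equal to $1$ outside a larger Euclidean ball. Applying $\Delta-s_j(2-s_j)$ to the product gives a function $F\in L^2(\mathbb H^3)$ with Euclidean-bounded support. The resolvent formula on $\mathbb H^3$ gives
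$$f_j(z_t)=\int\frac{e^{-(s_j-1)d(z_t,z')}}{4\pi\sinh d(z_t,z')}F(z')\,dz'.$$
For $z'=(\xi,y)$ in the support, the kernel is $(2\pi)^{-1}(y/t)^{s_j}(1+O(t^{-2}))$. The function $y^{s_j}$ is square integrable there, so the expansion follows. By (F3), both $a_j$ and $\int_{S_{q_0}}f_j$ are positive for the base eigenfunction. ∎

### Local densities

Let $\mathcal U$ be the set of unimodular $u\in\widehat{\mathcal O}^2$ with $u\equiv w\pmod{q_0}$. Curvature is constant modulo $q$ on each $\Gamma(q)$-orbit in $\mathcal C$. By the choice of $q_0$, the proportion of these orbits with $b\equiv j\pmod q$ is the probability that $H_0[u]\equiv j\pmod q$ for Haar-random $u\in\mathcal U$.

The quadratic form $H_0[u]$ is nondegenerate, so it is a submersion on the $p$-component of $\mathcal U$. Its distribution in $\mathbb Z_p$ therefore has a locally constant density $\sigma_p$, positive exactly at the values taken.

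For $p\nmid q_0$ there are $(p^2-1)(p^2-\chi(p))$ unimodular vectors modulo $p$. The form has square discriminant, so it takes each nonzero value on $p^3-p$ vectors, all of them unimodular. By Hensel's lemma,
$$\sigma_p(n)=\Big(1-\frac{\chi(p)}{p^2}\Big)^{-1}\times\begin{cases}1,&p\nmid n,\\1-\chi(p)/p,&p\mid n.\end{cases}$$
Hence $\prod_p\sigma_p(n)=A_{\mathcal C}(n)\mathfrak s(n)$, with $A_{\mathcal C}\geq0$ periodic. There are finitely many $\mathcal C$, so by compactness $n$ is admissible exactly when some $A_{\mathcal C}(n)$ is positive. Define
$$A=\sum_{\mathcal C}\beta_\delta(\mathcal C)A_{\mathcal C},\qquad r^\sharp(n)=\mathfrak s(n)\sum_{\mathcal C}\sum_{s\in\mathcal E}\beta_s(\mathcal C)A_{\mathcal C}(n)n^{s-1}.$$

Let $q_1$ be a multiple of $q_0$ that is a period of every $A_{\mathcal C}$, and let $q_1\mid q$. The identity
$$\mathfrak s(n)=\sum_{d\mid n}\frac{\mu(d)\chi(d)}d\tag{5.1}$$
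shows that the sum of $A_{\mathcal C}(n)\mathfrak s(n)$ over $n\le x$ with $n\equiv j\pmod q$ is $x$ times the probability above, plus $O(\log 2x)$. Sum Lemma 5.2 over the $O(q^6)$ relevant orbits and use partial summation. This gives
$$\sum_{n\equiv j\ (q)}\big(r(n)-r^\sharp(n)\big)\varphi(n/N)\ll q^{12}\|\varphi\|_{C^4}N^{2-1/50}.\tag{5.2}$$

## 6. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Put
$$S(\theta)=\sum_n\big(r(n)-r^\sharp(n)\big)\psi(n/N)e(n\theta).$$
If $\theta\notin\mathfrak m$, write $\theta=a/q+\beta$ with $q\le Q$ and $|\beta|\le Q/N$. Apply (5.2) modulo $qq_1$ with $\varphi(x)=\psi(x)e(N\beta x)$. It gives $S(\theta)\ll Q^{17}N^{2-1/50}$. These $\theta$ have measure $O(Q^2/N)$, so they contribute
$$O(Q^{36}N^{3-1/25})=O(N^{3-1/250})$$
to $\int|S|^2$.

On $\mathfrak m$, Proposition 4.1 handles $r$. For $r^\sharp$, truncate (5.1) at $d\le Q^{1/3}$. By Parseval, the discarded terms contribute $O(N^{3+\varepsilon}Q^{-2/3})$. What remains is a combination, with bounded coefficients, of $O(Q)$ functions $e(nj/q)n^{s-1}\psi(n/N)$ with $q\le q_1Q^{1/3}$. On $\mathfrak m$ we have $\|\theta+j/q\|>Q^{1/2}/N$, so their exponential sums are negligible by Poisson summation.

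Parseval now gives an absolute constant $c_*>0$ such that, whenever $\delta>\sigma$,
$$\sum_{N\le n\le2N}|r(n)-r^\sharp(n)|^2\ll N^{3-c_*}.$$
Set $\delta_0=\max(\sigma,\,2-c_*/2)$. For $\delta>\delta_0$ we have $3-c_*<2\delta-1$. Each term of $r^\sharp$ with $s<\delta$ has sum of squares $O(N^{2s-1+\varepsilon})$ in this range. Summing over dyadic ranges proves the theorem. ∎

*Proof of Corollary 2.* For admissible $n$ we have $A(n)\mathfrak s(n)\gg n^{-\varepsilon}$. Part 1 follows from Chebyshev's inequality on dyadic ranges.

By Cauchy–Schwarz, for any weight $F(n)\ll\log 2n$,
$$\sum_{n\le N}r(n)F(n)=\sum_{n\le N}A(n)\mathfrak s(n)n^{\delta-1}F(n)+O(N^{\delta-\eta/3}).$$
Take $F=1$, and then take $F$ to be $\log n$ on primes and $0$ elsewhere. The prime number theorem in progressions modulo $q_1$ gives part 2, with
$$\kappa=\frac{\text{mean of }A\text{ on }(\mathbb Z/q_1)^\times}{\text{mean of }A(n)\,\mathfrak s(\gcd(n,q_1))\text{ on }\mathbb Z/q_1}\ \prod_{p\nmid q_1}\Big(1-\frac{\chi(p)}{p^2}\Big)^{-1}.$$
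This is positive exactly when some invertible class modulo $q_1$ is admissible, which is equivalent to the stated condition.

For part 3 take $F=\mu$. By (5.1), $A\mathfrak s$ is a limit in mean of periodic functions, and $\mu$ has mean zero in every fixed progression. ∎

## 7. Proof of Proposition 3

Let $H_0$ be a Hermitian form of determinant $-D<0$ that takes integer values on $\mathcal O^2$ and has $b(H_0)=-1$. Let $G_\ell\subset\mathrm{SL}_2(\mathcal O)$ be the principal congruence subgroup of level $\ell$. Consider the circles of $G_\ell\cdot H_0$.

If two of them, $H$ and $H'$, crossed, then $0<|\det(H-H')|<4D$. But this determinant lies in $\ell^2|\operatorname{disc}K|^{-1}\mathbb Z$. So for large $\ell$ the planes are pairwise disjoint. They are locally finite by integrality.

Let $\mathcal P_\ell$ consist of the circle $H_0$ and the maximal ones among the other circles of the orbit inside it. After scaling by $D^{-1/2}$, its curvatures are integers and its outer curvature is $-1$.

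*It is a Kleinian packing.* Let $\mathcal D$ be the convex region bounded by the planes of $\mathcal P_\ell$, and let $\Gamma$ be its stabiliser in $G_\ell$. The interior of $\Gamma\backslash\mathcal D$ embeds in $G_\ell\backslash\mathbb H^3$, so it has finite volume. Its boundary consists of at most two copies of the finite-area arithmetic surface $S_\ell=(G_\ell)_{H_0}\backslash\Pi_{H_0}$.

In particular, each circle of $\mathcal P_\ell$ lies in the limit set of $\Gamma$. If an ideal boundary point of $\mathcal D$ were not a limit point, a half-space near it would lie in $\mathcal D$ and embed in $\Gamma\backslash\mathcal D$. This contradicts finite volume. So the limit set is exactly the complement of the discs. The unit neighbourhood of $\Gamma\backslash\mathcal D$ has finite volume, so $\Gamma$ is geometrically finite [Bw].

*The dimension tends to $2$.* Let $G_0$ be the stabiliser of $H_0$ in $\mathrm{SL}_2(\mathcal O)$. Fix a closed disc $B\subset\Pi_{H_0}$. The set $G_0B$ covers a positive proportion of $S_\ell$, independent of $\ell$.

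Fix $R$. For large $\ell$, no other plane of the orbit comes within $3R$ of $B$, since its matrix would be bounded and congruent to $H_0$ modulo $\ell$. The same holds for $G_0B$, because $G_0$ preserves the orbit. So the inward collar of width $R$ over $G_0B$, taken modulo $(G_\ell)_{H_0}$, embeds in $\Gamma\backslash\mathcal D$. As $R$ is arbitrary,
$$\operatorname{area}(S_\ell)/\operatorname{vol}(\Gamma\backslash\mathcal D)\to0.$$
The test function $\max(0,1-d(z,\mathcal D))$ shows that the bottom of the spectrum of $\Gamma\backslash\mathbb H^3$ tends to $0$. It equals $\delta(2-\delta)$ by [Su], since $\delta\ge1$. Hence $\delta\to2$.

For the first assertion of the proposition, let $H_0$ represent a circle of reduced curvature $-1$ in the Schmidt arrangement, scaled so that $b$ is the reduced curvature. Such a circle exists, and the form is integer-valued, by [St, Proposition 3.7].

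For the second, take $K=\mathbb Q(i)$ and $H_0=\mathrm{diag}(3,-1)$. The circle $|\xi|^2=3$ has no $K$-rational point, so no circle of the orbit has one. A point of tangency of $H$ and $H'$ would be determined by the kernel of the singular matrix $H\pm H'$, and so would be $K$-rational. Hence no two circles are tangent. ∎
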